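\documentclass{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\title{Nonstable $K$-theory of simple AH-algebras
\thanks{Subject classification: Primary 46L05, 46L35, 46L80; Secondary 55P60, 55R37.
Key words: simple AH-algebras, nonstable $K$-theory, Sullivan conjecture, exponential rank.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\CA}{$C^*$-algebra}
\newcommand{\hm}{homomorphism}
\newcommand{\QED}{\hfill\rule{1.5mm}{3mm}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\K}{{\cal K}}
\newcommand{\End}{{\rm End}}
\newcommand{\rk}{{\rm rank}\,}
\newcommand{\pc}{^{\wedge}_p}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}{\smallskip\noindent{\it Proof:} }

\begin{document}
\maketitle

\begin{abstract}
We show that every finite configuration in the nonstable $K$-theory of a finite complex occurs in a simple AH-algebra. Let $X$ be a connected finite complex. Fix finitely many failures of subequivalence between vector bundles over $X$, non-positive classes in $K^0(X)$, essential maps from $X$ to unitary groups, and non-homotopic pairs of maps from $X$ to simply connected finite complexes. Then all of them survive some unital embedding of $C(X)$ in a simple AH-algebra with a unique trace. They need not be detected by any characteristic class; the proof uses the Sullivan conjecture. We also determine exactly which finite order patterns occur in the $K_0$-groups of simple AH-algebras. The only constraint is a local-global principle over the primes, and it excludes some simple ordered groups. Finally, we obtain simple AH-algebras with non-abelian $U(A)/U_0(A)$ and with infinite exponential rank.
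\end{abstract}

\section{Introduction}

The subject of this paper is the part of Elliott's program which lies outside the reach of the classification theorems.

In \cite{Ln}, H. Lin classified the unital separable simple nuclear \CA s of tracial rank at most one which satisfy the UCT. These include the simple AH-algebras of very slow dimension growth, classified in \cite{EGL}. Much of \cite{Ln} is devoted to showing that such an algebra has no unstable behaviour. It has stable rank one, so projections cancel and $U(A)/U_0(A)=K_1(A)$. Its $K_0$-group is weakly unperforated, its exponential rank is at most $3+\varepsilon$, and its \hm s are governed by $K$-theory and traces (\cite{Ln}, 4.5, 4.8, 6.5 and 8.6). With the recent proof of the Toms--Winter conjecture (\cite{EH}, \cite{Th}), we now know which simple nuclear \CA s are regular.

Much less is known about the others. Vector bundles over a space of high dimension exhibit a great deal of unstable homotopy theory. How much of it can be present in a simple algebra?

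Villadsen showed that perforation and higher stable rank can be present (\cite{V1}, \cite{V2}). His ideas led to R\o rdam's simple algebra with a finite and an infinite projection (\cite{R}), to Toms's counterexample to classification (\cite{T2}), and to particular perforated orders on $\Z$ (\cite{EV}, \cite{T1}). More recent examples are simple AH-algebras which are not singly generated (\cite{ELN}) or not $K_1$-injective (\cite{T3}). Each of these papers treats one phenomenon. The usual method is to find an Euler or Chern class which detects it, and to follow that class through an inductive system.

Our first result removes the need for such a class.

\hd{Theorem A} (see 4.3). {\it Let $X$ be a connected finite complex. There is a unital embedding of $C(X)$ in a simple AH-algebra $A$ with a unique tracial state under which any prescribed finite set of statements of the following kinds remains true:

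{\rm (a)} a projection $P$ is not subequivalent to a projection $Q$;

{\rm (b)} a class in $K_0$ is not positive;

{\rm (c)} an element of a homotopy group of the unitary group of a matrix algebra is nontrivial.

\noindent At the same time, for finitely many pairs of non-homotopic maps $f,g:X\to Y$ into simply connected finite complexes, the \hm s $f^*,g^*:C(Y)\to A$ are not homotopic.}

\medskip

Conversely, every finite configuration of projections and unitaries in an AH-algebra comes from a finite complex. So simple AH-algebras obey exactly the same laws in nonstable $K$-theory as vector bundles do. The last sentence of the theorem shows that homotopy classes of \hm s into simple AH-algebras can distinguish any two maps between simply connected finite complexes which are not homotopic.

For the order on $K_0$ we can list these laws. If $\Gamma$ is an abelian group and $p$ is a prime, let $\Gamma_{p'}$ be the subgroup of elements of finite order prime to $p$.

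\hd{Theorem B} (see 6.4). {\it Let $\Gamma$ be a finitely generated abelian group and $\Sigma\subset\Gamma$ a finite set on which some \hm\ $\Gamma\to\Z$ is strictly positive. Let $M$ be the monoid generated by $\Sigma$, and let $g_1,\dots,g_r\in\Gamma$. The following are equivalent.

{\rm (1)} There are a unital simple AH-algebra $A$ and a \hm\ $\alpha:\Gamma\to K_0(A)$ with $\alpha(\Sigma)\subset K_0(A)_+\setminus\{0\}$ and $\alpha(g_j)\notin K_0(A)_+$ for all $j$.

{\rm (2)} For each $j$ there is a prime $p$ with $g_j\notin M+\Gamma_{p'}$.}

\medskip

For example, if $2s=0$ and $3t=0$, and if $x+s$ and $x+t$ are positive in the $K_0$-group of an AH-algebra, then $x$ is positive. Hence some simple ordered groups do not order-embed in the $K_0$-group of any AH-algebra (6.5).

In section 5 we apply the construction to unitary groups. The group $U(A)/U_0(A)$ of a simple AH-algebra can be non-abelian, and the kernel of its map to $K_1(A)$ can contain any finite abelian group. There is also a single simple AH-algebra which contains all the configurations (a)--(c) and has infinite exponential rank.

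The inductive systems we use are Villadsen's from \cite{V2}: at each step one adds point evaluations twisted by the canonical line bundle over $\CP^N$. What is new is the reason that an obstruction survives. A solution of a problem for all $N$ gives a homotopy fixed point for the action of a cyclic group of prime order $p$ on the space of solutions. By the Sullivan conjecture, proved by Miller, Carlsson and Lannes, homotopy fixed points agree with actual fixed points after $p$-completion. The actual fixed points are the block diagonal solutions, and their first block solves the original problem.

We should say what is not proved. There is no isomorphism theorem here extending that of \cite{Ln}. Theorem A handles finitely many statements for each embedding, and Theorem B describes finite patterns, not the exact range of $K_0$ on simple AH-algebras.

The paper is arranged as follows. Section 2 states the results from homotopy theory that we need. Section 3 contains the two persistence lemmas, and section 4 the proof of Theorem A. Section 5 concerns unitary groups. Theorem B is proved in section 6.

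\medskip

We fix some terminology.

(i) A {\it finite complex} is a space homeomorphic to a finite simplicial complex. Bundles are Hermitian complex vector bundles. We write $E\preceq F$ if $E$ is isomorphic to a subbundle of $F$. A class in $K^0(X)$ is {\it positive} if it is the class of a bundle.

(ii) $\End(V)$ is the \CA\ of continuous endomorphisms of a bundle $V$. A {\it building block} is an algebra $C=\bigoplus_{j=1}^m\End(V_j)$, where $V_j$ is a nonzero bundle over a connected finite complex $X_j$. A unital AH-algebra is a limit of building blocks with unital connecting maps; see Theorem 2.1 of \cite{EGL}.

(iii) We identify a projection in $\End(V)\otimes\K$ with its range bundle. Then subequivalence of projections is the relation $\preceq$, and $K_0(\End(V))=K^0(X)$ as ordered groups.

(iv) $L$ is the canonical line bundle over $\CP^N$, unless stated otherwise. Pullbacks along coordinate projections are suppressed.

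(v) For a prime $p$, $\mu$ is the group of $p$-th roots of unity, and $\chi_1$ is its inclusion in the circle. A character of $\mu$ is identified with the associated line bundle over $B\mu$. Thus $L$ pulls back to $\chi_1$ under a map $B\mu\to\CP^\infty$. We choose $B\mu$ with finite skeleta.

\section{Vector bundles and $p$-completion}

\hd{2.1.} Let $Y\pc$ denote the Bousfield--Kan $p$-completion of a space $Y$ (\cite{BK}). We use four known theorems. In the first two, $Y$ is simply connected and of finite type.

\smallskip

(S1) (\cite{Su}, section 3) For a finite complex $W$, the set $[W,Y\pc]$ has a compact Hausdorff topology, natural in $W$ and $Y$. If $W$ is a CW complex with finite skeleta $W^{(k)}$, then $[W,Y\pc]=\varprojlim\,[W^{(k)},Y\pc]$.

\smallskip

(S2) (\cite{Su}, section 3; \cite{MP}, Chapter 13) For a finite complex $W$, the map $[W,Y]\to\prod_p[W,Y\pc]$ is injective. Moreover, $Y$ is the homotopy pullback of
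$$
\prod_pY\pc\longrightarrow\Big(\prod_pY\pc\Big)_\Q\longleftarrow Y_\Q .
$$

(S3) (\cite{DZ}, \cite{La}; see also Theorem 3.2 of \cite{JMO}) The operation $(G_\chi)\mapsto\bigoplus_\chi G_\chi\otimes\chi$, where $\chi$ runs over the characters of $\mu$, induces a weak equivalence
$$
\coprod_{\sum r_\chi=r}\ \prod_\chi BU(r_\chi)\pc\longrightarrow{\rm Map}(B\mu,BU(r)\pc).
$$

(S4) (The Sullivan conjecture; \cite{Mi}, \cite{Ca}, \cite{La}, \cite{DMN}) If $S$ has the equivariant homotopy type of a finite $\mu$-complex, then the natural map $(S^\mu)\pc\to(S\pc)^{h\mu}$ to the homotopy fixed points is a weak equivalence.

\hd{2.2. Definition} A {\it $p$-adic bundle} of rank $r$ over $W$ is an element of $[W,BU(r)\pc]$. Such bundles can be added. Each has Chern classes in $H^*(W;\Z_p)$ and a class in $K^0(W;\Z_p)$. An ordinary bundle gives a $p$-adic bundle, which we denote by the same letter.

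Let $X$ be a connected finite complex. By (S3), a $p$-adic bundle $G$ over $X\times B\mu$ has a unique decomposition $G=\bigoplus_\chi G_\chi\otimes\chi$ with $p$-adic bundles $G_\chi$ over $X$. Since the map in (S3) respects direct sums, so does this decomposition. We call the summand for the trivial character the {\it fixed part} of $G$.

\hd{2.3. Lemma} {\it Let $X$ be a connected finite complex.

{\rm (1)} Let $E$ and $F$ be bundles over $X$. If for each prime $p$ there is a $p$-adic bundle $G_p$ with $E\oplus G_p=F$, then $E\preceq F$.

{\rm (2)} Let $x\in K^0(X)$. If for each prime $p$ there is a $p$-adic bundle $G_p$ whose class in $K^0(X;\Z_p)$ is $x$, then $x$ is positive.}

\pf In both cases the $G_p$ have a common rank $r$. Their total Chern classes are the images of one integral class, namely $c(F)c(E)^{-1}$ in (1) and $c(x)$ in (2).

Take $Y=BU(r)$ in (S2). The Chern classes identify $Y_\Q$ with $\prod_{i\le r}K(\Q,2i)$, and $(\prod_pY\pc)_\Q$ with $\prod_{i\le r}K(\Q\otimes\prod_p\Z_p,2i)$. So the family $(G_p)$ and the integral class define compatible maps from $X$ into the pullback diagram. This gives a bundle $G$ whose completions are the $G_p$.

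In case (1), $E\oplus G\cong F$ by the injectivity in (S2). In case (2), $[G]-x$ vanishes in $K^0(X)\otimes\Z_p$ for every $p$. Since $K^0(X)$ is finitely generated, $[G]=x$. \QED

\section{Twisting by a line bundle}

The next lemma replaces the usual computation of an Euler class.

\hd{3.1. Lemma} {\it Let $X$ be a connected finite complex.

{\rm (1)} Let $E,F,R,R'$ be bundles over $X$ with $E\not\preceq F$. Then for all large $N$,
$$
E\oplus(R\otimes L)\not\preceq F\oplus(R'\otimes L)\quad\mbox{over }X\times\CP^N.
$$

{\rm (2)} Let $x,x'\in K^0(X)$, with $x$ not positive. Then $x+x'[L]$ is not positive over $X\times\CP^N$ for all large $N$.}

\pf By restriction, if either conclusion holds for one $N$, it holds for all larger $N$. Suppose that it holds for no $N$. Fix a prime $p$ and put $W=X\times B\mu$. Each skeleton $W^{(k)}$ maps into some $X\times\CP^N$ in such a way that $L$ pulls back to $\chi_1$.

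(1) Put $\tilde E=E\oplus(R\otimes\chi_1)$ and $\tilde F=F\oplus(R'\otimes\chi_1)$, and let $r=\rk\tilde F-\rk\tilde E$. By our assumption, the set
$$
\{G\in[W^{(k)},BU(r)\pc]:\tilde E\oplus G=\tilde F\mbox{ over }W^{(k)}\}
$$
is nonempty for each $k$. It is compact by (S1), so the inverse limit over $k$ is nonempty. By (S1) again, there is a $p$-adic bundle $G$ over $W$ with $\tilde E\oplus G=\tilde F$.

Taking fixed parts gives $E\oplus G_p=F$ for a $p$-adic bundle $G_p$ over $X$. This holds for every $p$. So $E\preceq F$ by 2.3, a contradiction.

(2) The same compactness argument gives a $p$-adic bundle $G=\bigoplus_\chi G_\chi\otimes\chi$ over $W$ whose class in $K^0(W;\Z_p)$ is $x+x'\chi_1$.

The class of $G$ is also $\sum_\chi[G_\chi]\chi$. Indeed, this formula holds for the universal bundle over $\prod_\chi BU(r_\chi)\times B\mu$, and $p$-completing the first factor does not change $p$-adic $K$-theory.

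By \cite{At}, $K^0(B\mu;\Z_p)$ is the free $\Z_p$-module on the characters, and $K^1(B\mu;\Z_p)=0$. Therefore
$$
K^0(W;\Z_p)=\bigoplus_\chi K^0(X;\Z_p)\,\chi .
$$
Comparing coefficients of the trivial character, we see that the fixed part of $G$ has class $x$. So $x$ is positive by 2.3, a contradiction. \QED

\medskip

A homotopy of \hm s from $C(Y)$ into an inductive limit need not lift to a finite stage. We therefore work with open conditions, which do lift.

\hd{3.2. Definition} Let $\theta$ be a noncommutative polynomial in $d$ variables. For a finite dimensional Hilbert space $H$, put
$$
S(H)=\{h=(h_1,\dots,h_d)\in B(H)_{s.a.}^d:\|h_i\|<1\mbox{ for all }i,\ \|\theta(h)\|<1\}.
$$
This is an open semialgebraic set, invariant under unitary conjugation. By equivariant triangulation, it has the equivariant homotopy type of a finite complex for every finite group of unitaries. A block diagonal tuple lies in $S(H\oplus H')$ if and only if its blocks lie in $S(H)$ and $S(H')$.

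For a bundle $V$ over a finite complex $W$, let $S(V)\to W$ be the fibre bundle with fibres $S(V_w)$. Two sections of $S(V)$ are {\it $p$-homotopic} if they become homotopic as sections of the fibrewise $p$-completion (\cite{BK}, I.8). Homotopic sections are $p$-homotopic.

\hd{3.3. Lemma} {\it Let $s_0,s_1$ be sections of $S(V)$ which are not $p$-homotopic, and let $t_0,t_1\in S(H)$. Then for all large $N$, the sections $s_i\oplus(t_i\otimes1)$ of $S(V\oplus(H\otimes L))$ over $W\times\CP^N$ are not $p$-homotopic.}

\pf As before, we may suppose for a contradiction that they are $p$-homotopic for every $N$.

Let $\mu$ act on $V\oplus H$, trivially on $V$ and by $\chi_1$ on $H$. It then acts by conjugation on the bundle $S'=S(V\oplus H)$ over $W$. The fixed tuples are the block diagonal ones, so
$$
(S')^\mu=S(V)\times S(H).
$$
The pullback of $S(V\oplus(H\otimes L))$ to $W\times B\mu$ is the Borel construction of $S'$. Our two sections come from the fixed sections $(s_i,t_i)$.

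The $p$-completion is the homotopy limit of the Bousfield--Kan tower. Apply the $k$-th stage of this tower fibrewise, and restrict to $W\times B\mu^{(k)}$. Let ${\cal H}_k$ be the space of homotopies between the two resulting sections. By assumption ${\cal H}_k$ is nonempty.

The fibres of $S'$ have finite mod $p$ homology. So the stages of their towers have finitely many components and finite homotopy groups. As the base is a finite complex, $\pi_0({\cal H}_k)$ is finite. Hence $\varprojlim\pi_0({\cal H}_k)$ is nonempty, and so is the homotopy limit of the ${\cal H}_k$.

A point of this homotopy limit is a homotopy between the two sections in the completed bundle over $W\times B\mu$. Equivalently, it is a homotopy between sections of the bundle over $W$ with fibres $((S'_w)\pc)^{h\mu}$. By (S4), the map to this bundle from the fibrewise completion of $(S')^\mu$ is a weak equivalence on each fibre. It therefore induces a bijection on homotopy classes of sections over $W$.

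Thus $(s_0,t_0)$ and $(s_1,t_1)$ are $p$-homotopic in $S(V)\times S(H)$. Projecting to $S(V)$ gives a contradiction. \QED

\section{The embedding theorem}

\hd{4.1. Definition} Let $C=\bigoplus_j\End(V_j)$ be a building block over spaces $X_j$. Let $\pi$ be a unital representation of $C$ on a finite dimensional space $H$, and let $N\ge1$. Put
$$
C'=\bigoplus_j\End\big(V_j\oplus(H\otimes L)\big),
$$
where the $j$-th bundle is over $X_j\times\CP^N$. Define a unital monomorphism $\phi:C\to C'$ by
$$
\phi(a)_j=a_j\oplus(\pi(a)\otimes1_L).
$$
We call $\phi$ the {\it twisting step} determined by $\pi$ and $N$. We also allow finitely many {\it new summands} $C(X,B(H))$ in $C'$, on which $\phi(a)$ is the constant function $\pi(a)$.

On $K$-theory, $\phi_*(x)_j=x_j+\pi_*(x)[L]$. Since $1$ and $[L]$ are linearly independent over $K^*(X_j)$, the map $\phi_*$ is injective.

\hd{4.2. Lemma} {\it Suppose that a sequence of twisting steps $\phi_n:C_n\to C_{n+1}$ is constructed inductively. The representation $\pi_n$ can be chosen before $N_n$ and before the new summands, in such a way that $A=\lim(C_n,\phi_n)$ is simple and has a unique tracial state, whatever the later choices are.}

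\pf Choose finite subsets ${\cal F}_n$ of the unit balls of the $C_n$ as the construction proceeds. By a diagonal procedure we can arrange that $\phi_n({\cal F}_n)\subset{\cal F}_{n+1}$ and that the union is dense in the unit ball of $A$.

Let $\pi_n$ be a sum of point evaluations which annihilates no nonzero element $(a^*a-1/2)_+$ with $a\in{\cal F}_n$. Repeat it until its dimension is at least $2^n$ times that of every irreducible representation of $C_n$. The restriction to $C_n$ of an irreducible representation of $C_{n+1}$ is either $\pi_n$, or the sum of $\pi_n$ and an irreducible representation of $C_n$.

It follows that each of these nonzero elements becomes full in $C_{n+1}$. A nonzero ideal $I$ of $A$ contains an element of norm one. This element is within $1/4$ of some $a\in{\cal F}_n$. Then $(a^*a-1/2)_+$ is nonzero and lies in $I$, so $I=A$.

It also follows that
$$
|\tau(\phi_n(a))-{\rm tr}(\pi_n(a))|\le2^{1-n}\|a\|
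$$
for all $a\in C_n$ and all tracial states $\tau$ of $C_{n+1}$. So any two tracial states of $A$ agree. One exists by compactness. \QED

\hd{4.3. Theorem} {\it Let $C$ be a building block. Suppose that finitely many of each of the following are given:

{\rm (a)} pairs of projections $P,Q\in C(Z)\otimes C\otimes\K$, with $Z$ a finite complex, such that $P\not\preceq Q$;

{\rm (b)} classes $x\in K_0(C)\setminus K_0(C)_+$;

{\rm (c)} nontrivial elements $u\in\pi_k(U(P(C\otimes\K)P))$, with $k\ge0$ and $P\in C\otimes\K$ a projection;

{\rm (d)} when $C=C(X)$ with $X$ connected, pairs of non-homotopic maps $f,g:X\to Y$, with $Y$ a simply connected finite complex.

Then there are a unital simple AH-algebra $A$ with a unique tracial state and a unital monomorphism $\iota:C\to A$, injective on $K$-theory, with the following properties.

{\rm (a$'$)} The image of $P$ is not subequivalent to that of $Q$ in $C(Z)\otimes A\otimes\K$.

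{\rm (b$'$)} $\iota_*(x)\notin K_0(A)_+$.

{\rm (c$'$)} The image of $u$ in $\pi_k(U(\iota(P)(A\otimes\K)\iota(P)))$ is nontrivial.

{\rm (d$'$)} The \hm s $\iota\circ f^*,\,\iota\circ g^*:C(Y)\to A$ are not homotopic.}

\pf We first reduce (c) to (a). Glue two copies of $P$ over the hemispheres of $S^{k+1}$ by means of $u$. This gives a projection $P_u\in C(S^{k+1})\otimes C\otimes\K$, and the construction is natural in $C$ up to equivalence. If $u$ becomes trivial over some algebra, then $P_u$ becomes equivalent to $1\otimes P$ there.

Over $C$ itself, $P_u\not\preceq1\otimes P$. Otherwise the two would be equivalent, since their ranks agree. An equivalence would write $u$ as $v_+^{-1}v_-$, where $v_\pm$ extend over the disc, and $u$ would be trivial. So it suffices to add the pair $(P_u,1\otimes P)$ to the list (a).

Next we prepare (d). Embed $Y$ as a polyhedron in $(-1,1)^d$, and choose an open neighbourhood $\Omega$ which retracts onto $Y$. Choose a polynomial $\theta$ with $|\theta|<1$ on $Y$ and $|\theta|>1$ on $[-1,1]^d\setminus\Omega$. Order its monomials in any way, and define $S(\cdot)$ as in 3.2. Then $Y\subset S(\C)\subset\Omega$.

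For any unital \hm\ $C(Y)\to\End(V)$, the images of the coordinate functions form a section of $S(V)$. Let $s_f$ and $s_g$ be the sections obtained from $f^*$ and $g^*$. By (S2), $f$ and $g$ differ in $[X,Y\pc]$ for some prime $p$. Composing with the retraction $S(\C)\to Y$, we see that $s_f$ and $s_g$ are not $p$-homotopic. Fix this $p$ for the pair $(f,g)$.

Now put $C_1=C$, and construct twisting steps without new summands, choosing $\pi_n$ as in 4.2. We maintain the following three conditions at every stage.

(1) The image of each $P$ is not subequivalent to the image of the corresponding $Q$.

(2) The image of each $x$ is not positive.

(3) The images of $s_f$ and $s_g$ are not $p$-homotopic.

Suppose that they hold for $C_n$, and that $\pi_n$ has been chosen.

In (1), subequivalence fails over some connected component of some $Z\times X_j$. Let $E$ and $F$ be the range bundles there. The step replaces them by $E\oplus(R\otimes L)$ and $F\oplus(R'\otimes L)$. Here $R$ and $R'$ are the bundles over $Z$ obtained by applying ${\rm id}\otimes\pi_n\otimes{\rm id}$ to the two projections. By 3.1 (1), condition (1) holds for $C_{n+1}$ when $N_n$ is large.

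Condition (2) is treated in the same way by 3.1 (2). Condition (3) is treated by 3.3, with $t_0,t_1$ the values of $\pi_n$ on the two tuples. There are only finitely many requirements, so one $N_n$ meets them all.

Let $A$ be the limit and $\iota$ the canonical map. By 4.1 and 4.2, only (a$'$), (b$'$) and (d$'$) remain to be checked. A subequivalence of projections, or the positivity of a class, holds in the limit only if it holds at some finite stage. This gives (a$'$) and (b$'$).

Suppose that $\iota\circ f^*$ and $\iota\circ g^*$ were homotopic. Applying the homotopy to the coordinate functions gives a tuple $h$ of selfadjoint elements of $C([0,1],A)$ with $\|h_i\|<1$ and $\|\theta(h)\|<1$. Approximate $h$ by a tuple in some $C([0,1],C_n)$ with the same endpoints. The strict inequalities persist. We obtain a homotopy of sections between the images of $s_f$ and $s_g$, contrary to (3). \QED

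\hd{4.4. Remark} Consider finitely many projections, unitaries and $K_0$-classes over an AH-algebra, subject to finitely many equivalences, subequivalences, homotopies and positivity conditions. They come from a building block in which the same conditions hold. Any such condition that fails in the limit also fails in that block. So 4.3 accounts for every finite configuration of this kind.

\hd{4.5. Example} Let $m\ge2$, and suppose that $\pi_k(S^m)$ is finite. Apply 4.3 to $X=S^k$ and $Y=S^m$. We obtain a simple AH-algebra $A$ such that $\pi_k(S^m)$ injects into the set of homotopy classes of unital \hm s $C(S^m)\to A$. When $k>m$, all of these \hm s have the same $KK$-class.

\section{The unitary group}

For unitary groups, a finite list of elements is enough to control the whole group.

\hd{5.1. Theorem} {\it Let $X$ be a connected finite complex and $d\ge0$. There is a unital embedding of $C(X)$ in a simple AH-algebra $A$ with a unique tracial state such that
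$$
\pi_k(U(M_n(C(X))))\longrightarrow\pi_k(U(M_n(A)))
$$
is injective for all $k\le d$ and all $n\ge1$.}

\pf The group on the left is finitely generated and nilpotent. Rationally, $U(n)$ is a retract of the infinite unitary group. So the kernel of the map from this group to $K_{k+1}(C(X))$ is torsion, and hence finite (see \cite{HMR}). The kernel is trivial when $2n>\dim X+k$.

Apply 4.3 (c) to the finitely many nontrivial elements of all these kernels. Every other nontrivial element survives because $\iota$ is injective on $K$-theory. \QED

\hd{5.2. Corollary} {\it {\rm (1)} There is a unital simple AH-algebra $A$ with a unique tracial state such that $U(A)/U_0(A)$ is not abelian.

{\rm (2)} For every finite abelian group $G$ there is such an algebra in which the kernel of $U(A)/U_0(A)\to K_1(A)$ contains $G$.}

\pf (1) The group $SU(2)$ is not homotopy commutative (\cite{Sa}), and as a space it is a retract of $U(2)$. So the two coordinate projections of $S^3\times S^3$ have a nontrivial commutator in $\pi_0(U(C))$, where $C=M_2(C(S^3\times S^3))$. Apply 4.3 (c) to this commutator.

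(2) By \cite{Bo}, $\pi_{2n}(U(n))=\Z/n!\Z$. Let $X$ be a wedge of $r$ copies of $S^{2n}$, and let $C=M_n(C(X))$. Then $\pi_0(U(C))=(\Z/n!\Z)^r$ and $K_1(C)=0$. The first group contains $G$ when $n$ and $r$ are large. Apply 4.3 (c) to its nontrivial elements. \QED

\medskip

Exponential rank is a metric property, not a homotopy invariant, and it needs a separate argument. Phillips showed in \cite{Ph} that it is unbounded on homogeneous algebras. We use path spaces, as he did, together with Villadsen's device of passing to the zero set of the off-diagonal entries.

\hd{5.3. Lemma} {\it Let $m\ge1$ and $k\ge2$. There are a contractible finite complex $X$ and a unitary $u\in C(X,M_k)$ with the following property. Let
$$
B=\CP^{N_1}\times\cdots\times\CP^{N_l},\qquad R=\bigoplus_iL_i^{\oplus r_i},\qquad N_i\ge mkr_i .
$$
Then for every unitary $v\in\End(R)$ and all selfadjoint $h_1,\dots,h_m\in\End(\C^k\oplus R)$ over $X\times B$,
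$$
\|u\oplus v-e^{ih_1}\cdots e^{ih_m}\|\ge1 .
$$}

\pf All cohomology in this proof is rational. Fix $\omega\in H^3(U(k))$ restricting to a generator on $SU(2)$. For a family $\gamma$ of based loops in $U(k)$ parametrized by a space $O$, let $\xi(\gamma)\in H^2(O)$ be the integral of $\gamma^*\omega$ over the circle. It is additive under concatenation of loops.

The ring $H^*(\Omega SU(2))$ is polynomial on the class $\xi$ of the tautological family. Fix $n$ with $2n>mk^2$. Choose a finite complex $K$ and a family $\kappa$ of loops in $SU(2)$ over $K$ such that $z=\xi(\kappa)$ satisfies $z^n\ne0$.

Let $X=(K\times[0,1])/(K\times\{0\})$, and put $u(a,t)=\kappa_a(t)\in SU(2)\subset U(k)$. Identify $K$ with $K\times\{1\}$. Then $u=1$ on $K$.

Suppose that the norm in the statement is less than $1$. Let $h_j'\in C(X\times B,M_k)$ be the compression of $h_j$ to $\C^k$. The off-diagonal corners of the $h_j$ form a section of $R^{\oplus mk}$. Let $Z_0$ be its zero set. The Euler class of this bundle is
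$$
e=\prod_ic_1(L_i)^{mkr_i}\ne0 .
$$
On $Z_0$ the $h_j$ are block diagonal. Hence $Z_0$ is contained in the open set $O$ on which $\|u-e^{ih_1'}\cdots e^{ih_m'}\|<1$.

The section gives a relative Euler class in $H^*(O,O\setminus Z_0)\cong H^*(X\times B,(X\times B)\setminus Z_0)$. Multiplication by this class defines a map
$$
H^*(O)\longrightarrow H^*(X\times B)=H^*(B),\qquad w\mapsto w_!,
$$
with $1_!=e$. The same construction applies to $O_0=O\cap(K\times B)$. It is compatible with restriction, and it is linear over $H^*(K\times B)$.

To each point of $O$ attach the following loop. Go from $1$ to $u$ along the cone coordinate. Continue along the short logarithmic path to $e^{ih_1'}\cdots e^{ih_m'}$. Return to $1$ along $e^{ish_1'}\cdots e^{ish_m'}$, with $s$ decreasing from $1$ to $0$. Let $w\in H^2(O)$ be the class $\xi$ of this family.

Over $O_0$, this loop is $\kappa$ followed by a loop which depends only on $(h_1',\dots,h_m')$. That tuple ranges over an open subset of ${\mathbb R}^{mk^2}$. So $w-z$ is pulled back from this open set, and $(w-z)^n=0$ in $H^*(O_0)$. Therefore
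$$
\sum_{i=0}^n{n\choose i}(-z)^{n-i}\,(w^i)_!=0\quad\mbox{in }H^*(K)\otimes H^*(B).
$$
Each $(w^i)_!$ belongs to $H^*(B)$. The component of the sum in $H^{2n}(K)\otimes H^*(B)$ is therefore $(-z)^n\otimes e$. This is nonzero, a contradiction. \QED

\hd{5.4. Theorem} {\it There is a unital simple AH-algebra $A$ with a unique tracial state which has the following two properties.

{\rm (1)} For each $m$, some unitary in $U_0(A)$ has distance at least $1$ from every product of $m$ exponentials. In particular, $A$ has infinite exponential rank.

{\rm (2)} For every finite complex $X$ and every finite list of data {\rm (a)--(c)} of 4.3 for $C(X)$, there is an embedding $C(X)\otimes\K\to A\otimes\K$ which preserves that list.}

\pf Up to isomorphism of complexes, equivalence of projections and homotopy of unitaries, there are only countably many lists in (2). Enumerate them.

Start with $C_1=\C$, and construct twisting steps as in 4.2. At the $m$-th step let $k=\dim\pi_m$, and add new summands of two kinds. First add $C(X,M_k)$ for the complex $X$ of the $m$-th list. Then add $C(X_m,M_k)$, where $X_m$ and its unitary are given by 5.3 for $m$ and $k$. Extend this unitary by $1$ on the other summands to get $u_m\in C_{m+1}$. Since $X_m$ is contractible, $u_m\in U_0(C_{m+1})$.

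At each step $n$, choose $N_n$ large enough to preserve the finitely many lists already introduced, as in the proof of 4.3. Also require
$$
N_n\ge m\,\dim\pi_m\,\dim\pi_n\quad\mbox{for all }m<n .
$$
Then (2) follows as in 4.3.

At every later stage, the summand descending from $C(X_m,M_k)$ is of the form considered in 5.3, and the image of $u_m$ in it has the form $u\oplus v$. So $u_m$ has distance at least $1$ from the products of $m$ exponentials at every finite stage. The same is then true in $A$. \QED

\section{The order structure of $K_0$}

By 4.3, Theorem B is a question about vector bundles. We answer it with Chern classes modulo a prime $p$. Until 6.4, cohomology has coefficients in $\F_p$, and spaces are connected finite complexes up to homotopy.

\hd{6.1. Definition} For $x\in K^0(W)$, put
$$
f_x(t)=\sum_ic_i(x)\,t^{\rk x-i}\in H^{even}(W)[t,t^{-1}].
$$
Let $\nu(x)$ be the lowest exponent which occurs in $f_x$. Thus
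$$
\nu(x)=\rk x-\max\{i:c_i(x)\ne0\}.
$$
We have $f_{x+x'}=f_xf_{x'}$, and $\nu(x)\ge0$ whenever $x$ is positive. If $L$ is any line bundle and $y=c_1(L)$, the splitting principle gives $f_{x[L]}(t)=f_x(t+y)$.

For $x\in K^0(W)$ and $x'\in K^0(W')$, let $x\boxplus x'$ be the sum of their pullbacks to $W\times W'$. The K\"unneth formula over the field $\F_p$ gives
$$
\nu(x\boxplus x')=\nu(x)+\nu(x').
$$
We use the same notation for \hm s with values in these groups.

\hd{6.2. Lemma} {\it Let $E$ be a nonzero bundle over $W$, and let $x\in K^0(W)$ satisfy $\nu(x-[E])<0$. Let $L$ be the dual of the tautological line bundle over the projective bundle ${\mathbb P}(E)$. Then $E\otimes L$ has a trivial line subbundle, and $\nu(x[L])\le0$.}

\pf The inclusion $L^*\subset E$ gives the first assertion. For the second, put $y=c_1(L)$, so that
$$
H^{even}({\mathbb P}(E))=H^{even}(W)[y]/(f_E(y)).
$$
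Suppose that $\nu(x[L])\ge1$. Then $f_x(t+y)$ is a polynomial in $t$ without constant term. Substituting $t-y$ for $t$, we find that $f_x$ is a polynomial with $f_x(y)=0$. So $f_E$ divides $f_x$ in $H^{even}(W)[t]$. This means that $\nu(x-[E])\ge0$, a contradiction. \QED

\hd{6.3. Proposition} {\it Let $\Gamma$ be a finitely generated abelian group whose torsion subgroup is a $p$-group. Let $\Sigma\subset\Gamma$ be finite, and let $\rho:\Gamma\to\Z$ be a \hm\ with $\rho(s)\ge1$ for all $s\in\Sigma$. Let $M$ be the monoid generated by $\Sigma$.

For each $g\in\Gamma\setminus M$ there are a space $W$ and a \hm\ $\alpha:\Gamma\to K^0(W)$ such that $\nu(\alpha(g))<0$ and each $\alpha(s)$, $s\in\Sigma$, is the class of a nonzero bundle.}

\pf We first find a \hm\ $\beta$ with $\nu(\beta(g))<0$, paying no attention to $\Sigma$. Note that $g\ne0$.

If $g$ has infinite order, take $W$ to be a point, and take $\beta:\Gamma\to\Z$ with $\beta(g)<0$.

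Otherwise there are a power $q$ of $p$ and a \hm\ $\lambda:\Gamma\to\Z/q\Z$ with $\lambda(g)\ne0$. Let $\eta=[L]-1\in K^0(\CP^{q-1})$ and $y=c_1(L)$. Then $c(q\eta)=(1+y)^q=1$.

Consider the homotopy fibre of the map $\CP^{q-1}\to BU$ which classifies $q\eta$. It fibres over $\CP^{q-1}$ with fibre $U$. The exterior generators of $H^*(U)$ transgress to the Chern classes of $q\eta$, which vanish. So the projection is surjective on homology.

Choose a connected finite complex $W$ mapping to this homotopy fibre, whose homology still maps onto that of $\CP^{q-1}$. Then $q\eta=0$ over $W$, while $y^{q-1}\ne0$. Thus $\beta(x)=\lambda(x)\eta$ is a well defined \hm. If $\lambda(g)$ is represented by $a$ with $0<a<q$, then $c(\beta(g))=(1+y)^a$. Hence $\nu(\beta(g))=-a<0$.

We now prove the proposition by induction on $\rho(g)$. If $\rho(g)<0$, take $W$ to be a point and $\alpha=\rho$.

Let $\rho(g)\ge0$. For $s\in\Sigma$, the element $g-s$ is not in $M$, and $\rho(g-s)<\rho(g)$. So the induction hypothesis gives a \hm\ for $g-s$. Its value at $s$ is the class of a nonzero bundle $E$. Pull this \hm\ back to ${\mathbb P}(E)$ and multiply it by $[L]$. By 6.2, the result $\gamma_s$ has these properties:

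(1) $\gamma_s(s')$ is positive for all $s'\in\Sigma$;

(2) $\gamma_s(s)-1$ is positive;

(3) $\nu(\gamma_s(g))\le0$.

Choose $n$ so large that $\beta(s)+n$ is the class of a nonzero bundle for every $s\in\Sigma$. Let $\alpha$ be the external sum of $\beta$ and of $n$ copies of each $\gamma_s$. By (1) and (2), $\alpha(s)$ is the sum of $\beta(s)+n$ and a positive class. By (3),
$$
\nu(\alpha(g))=\nu(\beta(g))+n\sum_{s\in\Sigma}\nu(\gamma_s(g))<0 .
$$
\QED

\hd{6.4. Theorem} {\it Let $\Gamma$ be a finitely generated abelian group and $\Sigma\subset\Gamma$ a finite set on which some \hm\ $\Gamma\to\Z$ is strictly positive. Let $M$ be the monoid generated by $\Sigma$, and let $g_1,\dots,g_r\in\Gamma$. The following are equivalent.

{\rm (1)} There are a unital simple AH-algebra $A$ with a unique tracial state and a \hm\ $\alpha:\Gamma\to K_0(A)$ with $\alpha(\Sigma)\subset K_0(A)_+\setminus\{0\}$ and $\alpha(g_j)\notin K_0(A)_+$ for all $j$.

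{\rm (2)} There are a unital AH-algebra $A$ and a \hm\ $\alpha:\Gamma\to K_0(A)$ with $\alpha(\Sigma)\subset K_0(A)_+$ and $\alpha(g_j)\notin K_0(A)_+$ for all $j$.

{\rm (3)} For each $j$ there is a prime $p$ with $g_j\notin M+\Gamma_{p'}$.}

\pf That (1) implies (2) is clear.

Assume (2). Since $\Gamma$ is finitely presented and $\Sigma$ is finite, $\alpha$ lifts to the $K_0$-group of a building block in such a way that $\alpha(\Sigma)$ is still positive. Fix $j$. Over some component $X$ of the spectrum of this block, the class $x=\alpha(g_j)$ is not positive.

Suppose that $g_j\in M+\Gamma_{p'}$ for every $p$. Then for each $p$ there is a bundle $G_p$ over $X$ such that $x-[G_p]$ has finite order prime to $p$. So $[G_p]=x$ in $K^0(X;\Z_p)$. By 2.3 (2), $x$ is positive, a contradiction. This proves (3).

Assume (3), with $r\ge1$ as we may. For each $j$, apply 6.3 to $\Gamma/\Gamma_{p'}$, where $p$ is the prime given for $g_j$. We obtain $\alpha_j:\Gamma\to K^0(W_j)$ which sends $\Sigma$ to classes of nonzero bundles and sends $g_j$ to a class which is not positive.

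Put $C=\bigoplus_jC(W_j)$. The $\alpha_j$ combine to a \hm\ $\Gamma\to K_0(C)$ under which no $g_j$ is positive. Apply 4.3 (b) to these $r$ classes, and compose with $\iota_*$. Since $\iota_*$ is injective, the images of the elements of $\Sigma$ remain nonzero. This proves (1). \QED

\medskip

The hypothesis on $\Sigma$ costs nothing in (1). A tracial state of a simple algebra gives a real functional which is strictly positive on $\Sigma$, and this can be perturbed to a rational one. The necessity of (3) is an instance of the mixing of homotopy types (see \cite{HMR}).

\hd{6.5. Corollary} {\it Let $G=\Q\oplus\Z/6\Z$, with positive cone
$$
G_+=\{0,\ (1,\bar2),\ (1,\bar3)\}\cup\{(r,t):r>1\}.
$$
Then $(G,G_+)$ is a simple ordered group which admits no order embedding in the $K_0$-group of a unital AH-algebra.}

\pf The sum of two nonzero elements of $G_+$ has first coordinate at least $2$. So $G_+$ is a cone, and each of its nonzero elements is an order unit.

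Take $\Gamma=\Z\oplus\Z/6\Z$, $\Sigma=\{(1,\bar2),(1,\bar3)\}$ and $g=(1,\bar0)\notin G_+$. The element $g-(1,\bar3)$ has order $2$, and $g-(1,\bar2)$ has order $3$. Thus $g\in M+\Gamma_{p'}$ for every $p$. By 6.4, any \hm\ from $G$ to the $K_0$-group of a unital AH-algebra which is positive on $\Sigma$ sends $g$ to a positive class. \QED

\hd{6.6. Remark} If $\Gamma$ is torsion free, or if its torsion involves only one prime, then condition (3) of 6.4 says only that $g_j\notin M$. So the interaction of two different primes, as in 6.5, is the only source of finite order laws in simple AH-algebras beyond those of a simple ordered group.

\end{document}
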